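\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\side}{side}

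\begin{document}

\title[Average densities and rectifiability]{Average densities and rectifiability: superuniform measures, flat points, and a one-sided Preiss theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonzero Radon measure on $\RR^n$ is $s$-rectifiable if and only if, almost everywhere, its lower $s$-density is positive, finite, and equal to its lower average $s$-density. M\"orters obtained the case $s=1$ in 1997. Nothing is assumed about the upper density, and the two densities need only agree up to a factor close to $1$. One step of the proof is an analogue of the Badger--Lewis principle of detectability of flat points for measures that obey only a lower mass bound. As a by-product, we obtain a short proof of Preiss' density theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

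This article concerns Radon measures on $\RR^n$ whose density ratios stay near their lowest limiting value at most scales, though perhaps not at all of them. The following quantities give meaning to the word ``most''.

\begin{definition}[densities and average densities]
Let $0<s\le n$, let $\omega_s=\pi^{s/2}/\Gamma(1+s/2)$, and let $\mu$ be a Radon measure on $\RR^n$. Put $D_\mu(x,r)=\mu(B(x,r))/(\omega_sr^s)$.
\begin{itemize}
\item The \emph{lower density} of $\mu$ at $x$ is $\Theta_*(\mu,x)=\liminf_{r\downarrow0}D_\mu(x,r)$.
\item The \emph{lower average density} of $\mu$ at $x$ is
\[A_*(\mu,x)=\liminf_{\rho\downarrow0}\frac1{\log(1/\rho)}\int_\rho^1D_\mu(x,r)\,\frac{dr}r.\]
\end{itemize}
The upper versions $\Theta^*$ and $A^*$ are defined with $\limsup$.
\end{definition}

One always has $\Theta_*\le A_*\le A^*\le\Theta^*$. For surface measure on an $s$-dimensional $C^1$ submanifold, all four numbers equal $1$. An average, however, overlooks sparse sets of radii, and bad behavior on a sparse set of radii is enough to destroy rectifiability (see \S\ref{s:upper}). It is therefore not obvious that an equality between a density and an average density should have geometric consequences. We recall what is known.

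\begin{example}[$\Theta_*=\Theta^*$: the density theorems]
Suppose that $\mu\neq0$ and $0<\Theta_*=\Theta^*<\infty$ almost everywhere. Marstrand \cite{Mar64} proved that $s$ is an integer. Preiss \cite{Pre87}, completing a line of work begun by Besicovitch, proved that $\mu$ is $s$-rectifiable, and that it suffices for $\Theta^*/\Theta_*$ to be close to $1$. See \cite{DeL08} for an exposition and Pigati \cite{Pig26} for a recent new proof. Tolsa and Toro \cite{TT15} replaced convergence of the density ratios by a square function condition; see also \cite{Le26}. Each of these hypotheses constrains $D_\mu(x,r)$ at all small radii.
\end{example}

\begin{example}[average densities, $s$ not an integer]
Bedford and Fisher \cite{BF92} introduced average densities and showed that $A_*=A^*$ almost everywhere for many fractals. So the existence of an average density does not imply rectifiability. Falconer and Springer \cite{FS95} proposed comparing average densities with ordinary ones instead. Their work, as improved by Marstrand \cite{Mar96}, shows that the condition
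\begin{equation}\label{e:hyp}
0<\Theta_*(\mu,x)=A_*(\mu,x)<\infty\quad\text{for $\mu$-a.e. }x
\end{equation}
forces $s$ to be an integer. This extends Marstrand's theorem and raises the question of whether Preiss' theorem extends as well.
\end{example}

\begin{example}[$\Theta_*=A_*$, $s=1$]
M\"orters \cite{Mor97} proved that, for $s=1$, condition \eqref{e:hyp} is equivalent to rectifiability. This is the closest predecessor of the present paper. As far as we know, the question has remained open for every integer $s$ with $2\le s<n$, even for Ahlfors regular measures.
\end{example}

One step of our method has a parallel in the theory of local set approximation, whose terminology we borrow.

\begin{example}[detectability]
Badger and Lewis \cite[\S\S5--6]{BL15} study sets that are approximated at all small scales by a class $\cS$ of models. They call a class $\cT$ \emph{detectable} in $\cS$ if a model that is close to $\cT$ at one scale must become arbitrarily close to $\cT$ at smaller scales. In that case one good scale governs all finer scales. An approximated set then splits into a part where every tangent belongs to the closure of $\cT$ and a part where no tangent does. Their theory builds on the connectedness argument for tangent measures in \cite{Pre87}.
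\end{example}

Our purpose is to answer the question in every dimension. We prove the following (Theorem \ref{t:main} and Corollary \ref{c:main}).
\begin{quotation}
\emph{For $0<s\le n$ there is $\eps_*=\eps_*(n,s)>0$ with this property. If $\mu$ is a nonzero Radon measure on $\RR^n$ and}
\[0<\Theta_*(\mu,x)<\infty,\qquad A_*(\mu,x)\le(1+\eps_*)\,\Theta_*(\mu,x)\]
\emph{for $\mu$-a.e.\ $x$, then $s$ is an integer and $\mu$ is $s$-rectifiable. In particular, \eqref{e:hyp} characterizes rectifiable measures.}
\end{quotation}
The natural models here are the \emph{superuniform} measures, which satisfy $D_\nu(y,t)\ge1$ at every point of the support and every radius (\S\ref{s:models}). Flat measures are not detectable in this class in the pointwise sense. We show that they are detectable outside a set of small measure: one flat scale places almost all of the mass on a Lipschitz graph (\S\ref{s:detect}). We then find a flat scale using the average density (\S\ref{s:approx}) and deduce a decomposition of Badger--Lewis type (\S\ref{s:decomp}). Applications and open problems appear in \S\ref{s:app}.

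The main new tool is an inequality for measures of full dimension (\S\ref{s:full}). Suppose that every ball centered on the support of a measure $\theta$ on $\RR^m$ carries at least its volume. Then, roughly speaking, the total variation distance from $\theta$ to Lebesgue measure is at most a constant times the difference of their total masses. We apply this to the orthogonal projection of $\mu$ onto an approximating plane. In a proof of Preiss' theorem, it replaces both the analysis of uniform measures at infinity and the Marstrand--Mattila criterion.

\begin{remark}
The constants in \S\S\ref{s:full}--\ref{s:detect} are effective and do not depend on the ambient dimension $n$. That dimension enters only in the search for a flat scale.
\end{remark}

\section{Blow-ups and model measures}\label{s:models}

We fix $0<s\le n$. Balls $B(x,r)$ are closed and Euclidean, and $\mu|_E$ is the restriction of $\mu$ to $E$. Hausdorff measure $\cH^m$ is normalized to agree with Lebesgue measure on $m$-planes. The \emph{blow-up} of $\mu$ at $x$ and scale $r$ is the measure $\mu_{x,r}(E)=r^{-s}\mu(x+rE)$. We write $\Tan(\mu,x)$ for the set of weak limits of $\mu_{x,r_i}$ along sequences $r_i\to0$. Put
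\[F_R(\mu,\nu)=\sup\Big\{\Big|\int f\,d\mu-\int f\,d\nu\Big|:\ f\text{ is $1$-Lipschitz},\ \spt f\subseteq B(0,R)\Big\}.\]
Then $\mu_i\to\nu$ weakly if and only if $F_R(\mu_i,\nu)\to0$ for every $R$.

A measure is \emph{$s$-rectifiable} if $s$ is an integer, the measure is absolutely continuous with respect to $\cH^s$, and it is carried by countably many Lipschitz graphs over $s$-planes. By convention, the zero measure is $s$-rectifiable for every $s$. We use three standard facts about a Radon measure $\mu$ and a Borel set $E$; see \cite[Chapters 2, 6, and 16]{Mat95}.
\begin{enumerate}[(F1)]
\item Almost every $x\in E$ is a \emph{density point} of $E$, meaning that $\mu(B(x,r)\setminus E)=o(\mu(B(x,r)))$ as $r\downarrow0$.
\item If $\Theta^*(\mu,\cdot)<\infty$ on $E$, then $\mu|_E\ll\cH^s$.
\item If $\mu|_E$ is $s$-rectifiable, then for almost every $x\in E$ there are $c\in(0,\infty)$ and an $s$-plane $V$ such that $\mu_{x,r}\to c\,\cH^s|_V$ and $D_\mu(x,r)\to c$ as $r\downarrow0$.
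\end{enumerate}

\begin{definition}[model classes]
Let $\nu$ be a Radon measure on $\RR^n$ with $0\in\spt\nu$. We call $\nu$
\begin{enumerate}[(i)]
\item \emph{superuniform} if $D_\nu(y,t)\ge1$ for all $y\in\spt\nu$ and $t>0$;
\item \emph{uniform} if $D_\nu(y,t)=1$ for all $y\in\spt\nu$ and $t>0$;
\item \emph{flat} if $s$ is an integer and $\nu=\cH^s|_V$ for a linear $s$-plane $V$.
\end{enumerate}
These classes are denoted by $\cS\supseteq\cU\supseteq\cF$.
\end{definition}

\begin{remark}\label{r:fail}
Adding a unit point mass at the origin to a flat measure gives a member of $\cS$. It is as close to $\cF$ as we like at large scales, but not at small scales. Thus $\cF$ is not detectable in $\cS$ at every point, and an exceptional set must be allowed.
\end{remark}

\begin{lemma}[limits]\label{l:limit}
Let $\eta_i\to0$. Let $\mu_i$ be Radon measures and $Y_i$ Borel sets such that $\mu_i(B(0,1/\eta_i)\setminus Y_i)\to0$ and
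\[|D_{\mu_i}(y,t)-1|\le\eta_i\quad\text{for all }y\in Y_i\text{ and }\eta_i\le t\le1/\eta_i.\]
Assume that $\liminf_i\mu_i(B(0,t))>0$ for every $t>0$. Then a subsequence of $(\mu_i)$ converges weakly to a member of $\cU$. In particular, $\cU$ is sequentially compact.
\end{lemma}

\begin{proof}
Fix $R$. Either $Y_i$ misses $B(0,R)$, or $B(0,R)\subseteq B(y,2R)$ for some $y\in Y_i$. Hence $\mu_i(B(0,R))$ is bounded, and a subsequence converges to a measure $\nu$. The last hypothesis gives $0\in\spt\nu$.

Let $y\in\spt\nu$. The $\mu_i$ measure of any open ball about $y$ is bounded below for large $i$, so there are $y_i\in Y_i$ with $y_i\to y$. For $0<\sigma<t$,
\[\limsup_i\mu_i(B(y_i,t-\sigma))\le\nu(B(y,t))\le\liminf_i\mu_i(B(y_i,t+\sigma)).\]
Letting $\sigma\downarrow0$ gives $D_\nu(y,t)=1$.
\end{proof}

The only structural fact about uniform measures that we need is the following form of Marstrand's theorem.

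\begin{theorem}[\cite{Mar64}, \cite{KP02}; see also \cite{DeL08}]\label{t:marstrand}
If $\nu\in\cU$, then $s$ is an integer, and $\Tan(\nu,y)$ contains a flat measure for some $y\in\spt\nu$.
\end{theorem}

Indeed, Kirchheim and Preiss \cite{KP02} show that $\spt\nu$ is a real analytic variety, and one may take for $y$ any regular point.

\section{Lower mass bounds in full dimension}\label{s:full}

In this section we work in $\RR^m$ and write $\lambda$ for Lebesgue measure. The letters $c$ and $C$ denote positive constants that depend only on $m$. Let $\chi(x)=\min\{1,(4-|x|)_+\}$.

\begin{theorem}[net excess controls total variation]\label{t:full}
There is $C_1=C_1(m)$ with the following property. Let $\theta$ be a Radon measure on $\RR^m$, let $S\subseteq\RR^m$ be closed, and let $0<\ell\le1/C_1$. Suppose that
\begin{enumerate}[(a)]
\item $\theta(B(v,t))\ge\lambda(B(v,t))$ for all $v\in S\cap B(0,5)$ and $0<t\le1$, and
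\item $\dist(y,S)\le\ell$ for all $y\in\RR^m$.
\end{enumerate}
Then
\[\int\chi\,d|\theta-\lambda|\le C_1\left(\Big|\int\chi\,d(\theta-\lambda)\Big|+\theta(B(0,5)\setminus S)+\ell\,\big(1+\theta(B(0,5))\big)\right).\]
\end{theorem}

Throughout, $h=\theta-\lambda$. The plan is to write the constant function $1$, up to a small error, as a positive combination of radial bumps centered on $S$. Each bump has nonnegative $h$-integral. If the bumps are $1/\eps$ times as wide as the nearby holes in $S$, the error can be made smaller than any power of $\eps$. Each hole, on the other hand, produces a gain that is a fixed power of $\eps$.

Let $\varphi(x)=c\exp(-1/(1-|x|^2))$ for $|x|<1$ and $\varphi(x)=0$ otherwise, where $c$ is chosen so that $\int\varphi=1$. Put $\varphi_\rho(x)=\rho^{-m}\varphi(x/\rho)$. For a smooth radial function $\zeta(x)=\zeta_0(|x|)$ supported in $B(0,\rho)$, Fubini's theorem gives
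\begin{equation}\label{e:layer}
\int\zeta(x-v)\,dh(x)=-\int_0^\rho\zeta_0'(t)\,h(B(v,t))\,dt.
\end{equation}
The profile $\varphi_0$ of $\varphi$ is nonincreasing, and $-\varphi_0'(t)\ge ct$ on $[0,1/2]$. Consequently, if $h(B(v,t))\ge0$ for all $t\le\rho$, then
\begin{equation}\label{e:bump}
\int\varphi_\rho(x-v)\,dh(x)\ge\frac c{\rho^{m+2}}\int_0^ah(B(v,t))\,t\,dt\ge0\quad\text{for }0<a\le\rho/2.
\end{equation}

We prepare for the proof of Theorem \ref{t:full} with three lemmas.

\begin{lemma}[holes create excess]\label{l:hole}
Let $S$ be closed and nonempty, let $z\notin S$, and let $a=\dist(z,S)$. Suppose that $h(B(v,t))\ge0$ for all $v\in S\cap B(z,2a)$ and $0<t\le a$. Then either $\theta(B(z,2a)\setminus S)\ge ca^m$, or there is $v\in S\cap B(z,2a)$ with
\[\int_0^ah(B(v,t))\,t\,dt\ge ca^{m+2}.\]
\end{lemma}

\begin{proof}
By scaling, take $a=1$. Choose $y\in S$ with $|y-z|=1$, and put $X=S\cap B(y,1)$ and $b=2^{-m}/3$. The set $X$ lies in the compact set $B(y,1)\setminus\{x:|x-z|<1\}$, whose volume is at most $(1-3b)\omega_m$. So there is $t_0=t_0(m)\in(0,1/2]$ such that the closed $t_0$-neighborhood of $X$ has volume at most $(1-2b)\omega_m$.

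If $\theta(B(y,1)\setminus S)\ge b\omega_m$, the first alternative holds. Otherwise $\theta(X)\ge(1-b)\omega_m$, because $\theta(B(y,1))\ge\omega_m$. Let $\zeta=\varphi_{t_0}*\varphi_{t_0}$. By the Cauchy--Schwarz inequality,
\[\theta(X)^2\le(1-2b)\omega_m\int(\varphi_{t_0}*\theta|_X)^2\,d\lambda\le(1-2b)\omega_m\int_X\zeta*\theta\,d\theta.\]
Hence some $v\in X$ satisfies $\zeta*\theta(v)\ge(1-b)/(1-2b)\ge1+b$. The function $\zeta$ is smooth and radial, has integral $1$, and is supported in $B(0,1)$. Its profile satisfies $|\zeta_0'(t)|\le Ct$. By \eqref{e:layer},
\[b\le\zeta*h(v)\le C\int_0^1h(B(v,t))\,t\,dt.\qedhere\]
\end{proof}

From now on $K=3m+3$. For a cube $Q$, let $3Q$ be the closed concentric cube with three times the side length. The next lemma is a standard type of positive quadrature rule; compare \cite{Tch57}, \cite{MNW01}.

\begin{lemma}[quadrature]\label{l:quad}
There is $L=L(m)\ge3$ with the following property. Let $Q$ be a cube, let $S$ be a closed set with $\dist(y,S)\le3\side(Q)/L$ for all $y\in Q$, and let $v\in S\cap3Q$. Then there is a finitely supported positive measure $\sigma$ on $S\cap3Q$ such that $\sigma(\{v\})\ge c\,\lambda(Q)$ and
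\[\int p\,d\sigma=\int_Qp\,d\lambda\quad\text{for all polynomials $p$ of degree less than $K$.}\]
\end{lemma}

\begin{proof}
Take $\side(Q)=1$, and let $\|p\|=\sup_{3Q}|p|$. On the finite-dimensional space of polynomials in question, $\int_Q|p|\ge2c_1\|p\|$ and $\sup_{3Q}|\nabla p|\le C\|p\|$, with $c_1=c_1(m)>0$. If $p\ge0$ on $S\cap3Q$, then $p\ge-3C\|p\|/L$ on $Q$. For $L$ large it follows that
\[\int_Qp\ge\int_Q|p|-\frac{6C}L\|p\|\ge c_1\|p\|\ge c_1p(v).\]
Thus the functional $I(p)=\int_Qp-c_1p(v)$ is nonnegative on every $p$ that is nonnegative on $S\cap3Q$.

The evaluations at points of $S\cap3Q$ form a compact set of functionals, all equal to $1$ on the constant polynomial $1$. The convex cone that they generate is therefore closed. By the separation theorem it contains $I$. Adding the mass $c_1$ at $v$ gives $\sigma$.
\end{proof}

\begin{lemma}[approximate partition of unity]\label{l:partition}
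Let $\eps>0$ be sufficiently small, depending only on $m$. Let $r:\RR^m\to[0,\infty)$ be bounded and $1$-Lipschitz, and put $U=\{r>0\}$. Let $S$ be a closed set with $\dist(y,S)\le\eps^2r(y)$ for all $y\in U$. Let $v_i\in S\cap U$ be points such that the balls $B(v_i,r(v_i)/4)$ are disjoint.

Then there are a smooth function $\rho$ on $U$ with $c\eps r\le\rho\le\eps r$ and a positive measure $\tau$ on $S\cap U$ such that
\begin{equation}\label{e:atoms}
\tau(\{v_i\})\ge c\,\eps^{2m}r(v_i)^m\quad\text{for all }i,
\end{equation}
and the function $g(x)=\int\varphi_{\rho(y)}(x-y)\,d\tau(y)$ satisfies
\begin{equation}\label{e:unity}
|g-\one_U|\le C\eps^K\one_U\quad\text{on }\RR^m.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the radius.} The distance from $(y,0)\in\RR^{m+1}$ to the graph of $r$ lies between $r(y)/\sqrt2$ and $r(y)$. The regularized distance to this graph \cite[Chapter VI, Theorem 2]{Ste70} therefore provides $\varrho\in C^\infty(U)$ with
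\[cr\le\varrho\le r\quad\text{and}\quad|\nabla^j\varrho|\le C_jr^{1-j}\quad\text{for all }j.\]
Put $\rho=\eps\varrho$ and $k(x,y)=\varphi_{\rho(y)}(x-y)$ for $y\in U$. If $k(x,y)\ne0$, then $|x-y|\le\eps r(y)$. Hence $x\in U$ and $|x-y|\le2\eps r(x)$. In particular, $g$ will vanish outside $U$.

\emph{Step 2: a continuous partition of unity.} For $f\in C^\infty(U)$ define
\[Tf(x)=\int_Uk(x,y)f(y)\,dy,\qquad\|f\|_j=\max_{i\le j}\,\sup_U\,r^i|\nabla^if|.\]
We claim that
\begin{equation}\label{e:T}
\|Tf-f\|_j\le C_j\,\eps\,\|f\|_{j+1}.
\end{equation}
By scaling, it suffices to estimate derivatives at a point $x_0$ with $r(x_0)=1$. Put $G(y,z)=\varphi_{\varrho(y)}(z)f(y)$. For $y\in B(x_0,1/2)$, the $y$-derivatives of $G$ of order at most $j+1$ are bounded by $C_j\|f\|_{j+1}$. For $x$ near $x_0$, the substitution $y=x-\eps z$ gives
\[Tf(x)-f(x)=\int_{|z|\le3}\big(G(x-\eps z,z)-G(x,z)\big)\,dz.\]
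Differentiating in $x$ and using the mean value theorem proves \eqref{e:T}.

Now let $f=\sum_{i=0}^{K-1}(I-T)^i1$, so that $Tf=1-(I-T)^K1$. By \eqref{e:T},
\begin{equation}\label{e:f}
\|f-1\|_K\le C\eps\quad\text{and}\quad|Tf-1|\le C\eps^K\ \text{ on }U.
\end{equation}
In particular, $f\ge1/2$.

\emph{Step 3: moving the centers to $S$.} Consider the maximal half-open dyadic cubes $Q$ with $\side(Q)\le L\eps^2\inf_Qr$. They partition $U$. Since the parent of $Q$ fails this condition and $r$ is $1$-Lipschitz,
\[\tfrac13L\eps^2r(y)\le\side(Q)\le L\eps^2r(y)\quad\text{for all }y\in Q.\]
Hence $3Q\subseteq U$, and Lemma \ref{l:quad} applies to $Q$. Each $Q$ contains at most one of the points $v_i$. Let $\sigma_Q$ be given by Lemma \ref{l:quad}, with $v=v_i$ if $v_i\in Q$ and with $v$ arbitrary otherwise. Define $\tau=f\sum_Q\sigma_Q$. Then \eqref{e:atoms} holds.

Fix $x\in U$. The function $y\mapsto k(x,y)f(y)$ is supported in $B(x,2\eps r(x))$, and its derivatives of order $K$ are bounded by $C(\eps r(x))^{-m-K}$. If $3Q$ meets that ball, then $\side(Q)\le C\eps^2r(x)$ and $3Q\subseteq B(x,3\eps r(x))$. Subtract a Taylor polynomial of degree $K-1$ on $3Q$, and note that $\sigma_Q$ has total mass $\lambda(Q)$. This gives
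\[\Big|\int k(x,y)f(y)\,d\sigma_Q(y)-\int_Qk(x,y)f(y)\,dy\Big|\le C\eps^K\frac{\lambda(Q)}{(\eps r(x))^m}.\]
Summing over these cubes yields $|g(x)-Tf(x)|\le C\eps^K$. Together with \eqref{e:f}, this proves \eqref{e:unity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:full}]
Let $\eps$ be a small number, to be fixed at the end in terms of $m$. Until then, the constants $c$ and $C$ do not depend on $\eps$. Put $r_*=\eps^{-2}\ell$. By taking $C_1$ large we may assume that $r_*\le1/10$. Write $d=\dist(\cdot,S)$ and define
\[r(y)=\sup_{z\in\RR^m}\big(\eps^{-2}d(z)-|y-z|\big),\qquad U=\{r>0\}.\]
The function $r$ is $1$-Lipschitz, and $\eps^{-2}d\le r\le r_*$. In particular, $\RR^m\setminus S\subseteq U$. Set
\[u=\int_U\chi\,d\lambda,\qquad H=\Big|\int\chi\,dh\Big|.\]
By (a) and the differentiation theorem for measures, $h$ restricted to $S\cap B(0,5)$ is a positive measure. Consequently,
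\begin{equation}\label{e:reduce}
\int_U\chi\,dh\le H\quad\text{and}\quad\int\chi\,d|h|\le H+2u.
\end{equation}
It remains to estimate $u$.

\emph{Step 1: selecting holes.} Let $y\in U$, and let $z$ attain the supremum that defines $r(y)$. Then $r(z)\le r(y)+|y-z|=\eps^{-2}d(z)$. Hence $r(z)=\eps^{-2}d(z)$ and $|y-z|<r(z)$. By the $5r$-covering lemma, there are disjoint balls $B(z_i,r_i)$ with
\[r_i=r(z_i)=\eps^{-2}d(z_i)>0\quad\text{and}\quad U\subseteq\bigcup_iB(z_i,5r_i).\]
Keep only the indices for which $B(z_i,5r_i)$ meets $B(0,4)$. These balls lie in $B(0,5)$, so $\sum_ir_i^m\le C$.

Apply Lemma \ref{l:hole} at $z_i$, with $a_i=\eps^2r_i$. Let $I_1$ be the set of indices for which the first alternative holds. By disjointness,
\[\sum_{i\in I_1}r_i^m\le C\eps^{-2m}\,\theta(B(0,5)\setminus S).\]
For the remaining indices $i\in I_2$, let $v_i\in S\cap B(z_i,2a_i)$ be the point given by the second alternative. Since $\chi$ is $1$-Lipschitz and bounded by $1$,
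\begin{equation}\label{e:u}
u\le C\eps^{-2m}\,\theta(B(0,5)\setminus S)+C\sum_{i\in I_2}\chi(v_i)\,r_i^m+Cr_*.
\end{equation}

We have $r_i/2\le r(v_i)\le2r_i$ and $B(v_i,r(v_i)/4)\subseteq B(z_i,r_i)$. Thus Lemma \ref{l:partition} applies. With $\rho$, $\tau$, and $g$ as in that lemma, let
\[J=\int\chi(y)\Big(\int\varphi_{\rho(y)}(x-y)\,dh(x)\Big)\,d\tau(y).\]

\emph{Step 2: a lower bound for $J$.} By (a) and \eqref{e:bump}, the inner integral is nonnegative for all $y\in S\cap U\cap B(0,4)$. At $y=v_i$ we have $2a_i\le\rho(v_i)\le2\eps r_i$, so the inner integral is at least $c\,(a_i/\rho(v_i))^{m+2}\ge c\,\eps^{m+2}$. Using \eqref{e:atoms}, we obtain
\begin{equation}\label{e:Jlow}
J\ge c\,\eps^{3m+2}\sum_{i\in I_2}\chi(v_i)\,r_i^m.
\end{equation}

\emph{Step 3: an upper bound for $J$.} We have $J=\int w\,dh$, where
\[w(x)=\int\chi(y)\varphi_{\rho(y)}(x-y)\,d\tau(y).\]
Both $w$ and $\chi g$ vanish outside $B(0,5)$, and $|w-\chi g|\le r_*g\le2r_*$. By \eqref{e:unity},
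\[J\le\int_U\chi\,dh+C\eps^K\Big(\int_U\chi\,d\theta+u\Big)+2r_*(\theta+\lambda)(B(0,5)).\]
Now \eqref{e:reduce} gives $\int_U\chi\,d\theta\le H+u$. Hence
\begin{equation}\label{e:Jup}
J\le2H+C\eps^Ku+Cr_*\big(1+\theta(B(0,5))\big).
\end{equation}

Combine \eqref{e:u}, \eqref{e:Jlow}, and \eqref{e:Jup}, and recall that $K=3m+3$. We find that
\[u\le C\eps u+C\eps^{-3m-2}\Big(H+\theta(B(0,5)\setminus S)+r_*\big(1+\theta(B(0,5))\big)\Big).\]
Fix $\eps$ so small that $C\eps\le1/2$. Since $u$ is finite, the first term on the right can be absorbed. The theorem now follows from \eqref{e:reduce}.
\end{proof}

\section{Detectability of flat points}\label{s:detect}

We return to $\RR^n$ and take $s=m$ to be an integer. The next theorem is our substitute for detectability of $\cF$ in $\cS$. Once Theorem \ref{t:full} is available, its proof follows the pattern of the Lipschitz approximation in Allard's regularity theorem \cite{All72}, although no first variation is involved.

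\begin{theorem}[one flat scale governs the finer scales]\label{t:detect}
For every integer $m\ge1$ and every $\alpha\in(0,1)$ there is $\delta=\delta(m,\alpha)>0$ with the following property. Let $\mu$ be a Radon measure on $\RR^n$, let $E\subseteq\RR^n$ be closed, and let $V$ be a linear $m$-plane. Suppose that
\begin{enumerate}[(i)]
\item $D_\mu(x,r)\ge1-\delta$ for all $x\in E$ and $0<r\le2$,
\item $\mu(B(0,10)\setminus E)\le\delta$, and
\item $F_{10}(\mu,\cH^m|_V)\le\delta$.
\end{enumerate}
Then there is a Borel set $G\subseteq E\cap B(0,1)$, contained in the graph of an $\alpha$-Lipschitz map $V\to V^\perp$, such that $\mu(G)>0$, $\mu(B(0,1)\setminus G)\le\alpha$, and
\[D_\mu(x,r)\le1+\alpha\quad\text{for all }x\in G\text{ and }0<r\le2.\]
In particular, $\mu|_G$ is $m$-rectifiable.
\end{theorem}

\begin{proof}
Identify $V$ with $\RR^m$. Let $P$ be the orthogonal projection onto $V$, and write $B_V$ for balls in $V$. Constants again depend only on $m$. Define
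\[\theta=\frac1{1-\delta}P_\#\big(\mu|_{B(0,9)}\big),\qquad S=P(E\cap B(0,7))\cup\{v\in V:|v|\ge6\}.\]

\emph{Step 1: the hypotheses of Theorem \ref{t:full}.} A point $v\in S\cap B_V(0,5)$ equals $Px$ for some $x\in E\cap B(0,7)$. For $t\le1$, the ball $B(x,t)$ lies in $B(0,9)$ and projects into $B_V(v,t)$. So (i) gives hypothesis (a).

Let $y\in B_V(0,6)$ and $\ell\le1$. Testing (iii) with the function $(\ell-|x-y|)_+$ gives $\ell\,\mu(B(y,\ell))\ge c\ell^{m+1}-\delta$. Take $\ell=C\delta^{1/(m+1)}$ with $C$ large. Then $\mu(B(y,\ell))>\delta$, so $B(y,\ell)$ meets $E$ by (ii). This gives hypothesis (b).

\emph{Step 2: the error terms.} Let $N=\{x:7<|x|\le9,\ |Px|\le5\}$. The function $\min\{1,\dist(x,V),(10-|x|)_+\}$ vanishes on $V$ and equals $1$ on $N$. Hence $\mu(N)\le\delta$ by (iii). Together with (ii), this gives $\theta(B_V(0,5)\setminus S)\le C\delta$. Also, (iii) implies that $\theta(V)\le C$.

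Finally, the function $\chi(Px)\min\{1,(8-|x|)_+\}$ is $2$-Lipschitz. It agrees with $\chi$ on $V$ and with $\chi\circ P$ on $B(0,9)\setminus N$. Testing (iii) with it gives $|\int\chi\,d(\theta-\lambda)|\le C\delta$. By Theorem \ref{t:full},
\begin{equation}\label{e:TV}
|\theta-\lambda|(B_V(0,3))\le\eta,\quad\text{where }\eta=C\delta^{1/(m+1)}.
\end{equation}

\emph{Step 3: the good set.} Let $M$ be the set of $v\in B_V(0,1)$ such that $\theta(B_V(v,t))>(1+\sqrt\eta)\,\omega_mt^m$ for some $0<t\le2$. The Hardy--Littlewood maximal inequality and \eqref{e:TV} give $\lambda(M)\le C\sqrt\eta$. Using \eqref{e:TV} again, $\theta(M)\le C\sqrt\eta$. Put
\[G=\{x\in E\cap B(0,1):Px\notin M\}.\]
Then $\mu(B(0,1)\setminus G)\le\delta+C\sqrt\eta$, whereas $\mu(B(0,1))\ge c$ by (iii). For $x\in G$ and $r\le2$,
\[\mu(B(x,r))\le\theta(B_V(Px,r))\le(1+\sqrt\eta)\,\omega_mr^m.\]
This proves the required measure estimates when $\delta$ is small.

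\emph{Step 4: the graph.} Choose $\gamma\in(0,1/2)$ with $(1-2\gamma)^{-2}\le1+\alpha^2$. Let $x,y\in G$ be distinct, put $b=|x-y|\le2$, and suppose that $|Px-Py|\le(1-2\gamma)b$. The balls $B(x,(1-\gamma)b)$ and $B(y,\gamma b/2)$ are disjoint, and both project into $B_V(Px,(1-\gamma)b)$. Since $x,y\in E$ and $Px\notin M$, we obtain
\[(1-\gamma)^m+(\gamma/2)^m\le(1+\sqrt\eta)(1-\gamma)^m.\]
This is impossible once $\sqrt\eta<(\gamma/2)^m$. Therefore $|Px-Py|\ge(1-2\gamma)|x-y|$ for all $x,y\in G$, and $G$ is the graph of an $\alpha$-Lipschitz map on $P(G)$. Kirszbraun's theorem extends this map to $V$. The last assertion follows from (F2).
\end{proof}

\section{Local approximation by uniform measures}\label{s:approx}

To use Theorem \ref{t:detect} we need one flat scale. In this section we show that a nearly uniform scale is enough, and that the average density supplies one.

\begin{definition}[approximability]\label{d:approx}
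Let $\mu$ be a Radon measure, let $E$ be closed, and let $0<\eta<1$. We say that $(\mu,E)$ is \emph{$\eta$-approximable by $\cU$ at $(x,r)$} if $\mu'=\mu_{x,r}$ and $E'=(E-x)/r$ satisfy
\begin{enumerate}[({A}1)]
\item $D_{\mu'}(y,t)\ge1-\eta$ for all $y\in E'$ and $0<t\le1/\eta$,
\item $\mu'(B(0,1/\eta)\setminus E')\le\eta$, and
\item $F_{1/\eta}(\mu',\nu)\le\eta$ for some $\nu\in\cU$.
\end{enumerate}
\end{definition}

\begin{lemma}[one approximable scale suffices]\label{l:one}
There is $\eta_0=\eta_0(n,s)>0$ with the following property. If $(\mu,E)$ is $\eta_0$-approximable by $\cU$ at some $(x,r)$, then $s$ is an integer, and there is a Borel set $G\subseteq E$ such that $\mu(G)>0$ and $\mu|_G$ is $s$-rectifiable.
\end{lemma}

\begin{proof}
If $s$ is not an integer, then $\cU$ is empty by Theorem \ref{t:marstrand}, and there is nothing to prove. Let $s=m$ be an integer and suppose that the lemma fails. After rescaling, there are counterexamples $(\mu_i,E_i)$ that are $\eta_i$-approximable at $(0,1)$, with $\eta_i\to0$. Since $\cU$ is compact, we may assume that $\mu_i\to\nu\in\cU$.

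Let $\delta=\delta(m,1/2)$ be given by Theorem \ref{t:detect}. By Theorem \ref{t:marstrand}, there are $y$, $t$, and $V$ with $F_{10}(\nu_{y,t},\cH^m|_V)<\delta$. For large $i$, the measure $(\mu_i)_{y,t}$ and the set $(E_i-y)/t$ satisfy the hypotheses of Theorem \ref{t:detect}. Its conclusion contradicts the choice of $(\mu_i,E_i)$.
\end{proof}

A bound on $A_*(\mu,x)$ concerns balls centered at $x$, and only along a sequence of scales that may depend on $x$. We transfer it to nearby centers with a law of large numbers. This is an elementary relative of the shift invariance principle of M\"orters and Preiss \cite{MP98}. Martingale arguments of the same kind are standard in the theory of fractal distributions; see \cite{Hoc10}.

\begin{lemma}[averages produce approximable scales]\label{l:average}
For every $\eta\in(0,1)$ there is $\eps=\eps(n,s,\eta)>0$ with the following property. Let $E$ be compact with $\mu(E)>0$, and let $0<r_0\le1$. Suppose that
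\[D_\mu(x,r)\ge1\quad\text{and}\quad A_*(\mu,x)\le1+\eps\qquad\text{for all }x\in E\text{ and }0<r\le r_0.\]
Then $(\mu,E)$ is $\eta$-approximable by $\cU$ at some $(x,r)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a reduction.} There is $\beta=\beta(n,s,\eta)\in(0,\eta/2)$ for which the following criterion holds. Suppose that $x\in E$ and $r/\beta\le r_0$, and that there is a Borel set $Y\subseteq E$ with
\begin{equation}\label{e:crit}
\begin{gathered}
\mu(B(x,r/\beta)\setminus Y)\le2\beta r^s,\\
D_\mu(y,t)\le1+\beta\quad\text{for all }y\in Y\text{ and }\beta r\le t\le r/\beta.
\end{gathered}
\end{equation}
Then $(\mu,E)$ is $\eta$-approximable at $(x,r)$. Indeed, (A1) and (A2) are immediate. If (A3) failed for a sequence of examples with $\beta\to0$, their blow-ups would contradict Lemma \ref{l:limit}. Fix such a $\beta$.

\emph{Step 2: a dyadic grid.} Let $Q_k(x)$ be the cube of side $2^{-k}$ that contains $x$, in a translate of the standard dyadic grid. Call $k$ \emph{central} for $x$ if $x$ lies in the cube concentric with $Q_k(x)$ of half its side length. In that case $B(x,2^{-k-3})\subseteq Q_k(x)$. The doubling map on the torus is ergodic. By Birkhoff's theorem and Fubini's theorem, we can therefore choose the translate so that, for $\mu$-a.e.\ $x$, the central integers have natural density $2^{-n}$.

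\emph{Step 3: high cubes are rare.} Fix an integer $p$ such that
\[2^p\ge\sqrt n\quad\text{and}\quad(1+\beta)(1+2\sqrt n\,2^{-p})^{-s}\ge1+\beta/2.\]
Call a cube $Q$ of side $2^{-j}$ \emph{high} if $D_\mu(y,t)>1+\beta$ for some $y\in Q$ and some $t\in[2^{p-j},2^{p+1-j}]$. Let $H_j$ be the union of the high cubes of side $2^{-j}$.

Let $x\in E\cap H_j$, and let $y$ and $t$ be as above for $Q=Q_j(x)$. If $t+\sqrt n\,2^{-j}\le t'\le t+2\sqrt n\,2^{-j}$, then $B(y,t)\subseteq B(x,t')$, and so $D_\mu(x,t')\ge1+\beta/2$. If $2^{p+2-j}\le r_0$, it follows that
\[\int_{2^{p-j}}^{2^{p+2-j}}\big(D_\mu(x,t')-1\big)\,\frac{dt'}{t'}\ge2^{-p-3}\beta.\]
The integrand is nonnegative on $(0,r_0]$, and almost every $t'$ lies in at most two of these intervals. Since $A_*(\mu,x)\le1+\eps$, we conclude that
\begin{equation}\label{e:rare}
\liminf_{N\to\infty}\frac1N\sum_{j=1}^N\one_{H_j}(x)\le\frac{2^{p+4}\eps}\beta\quad\text{for all }x\in E.
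\end{equation}

\emph{Step 4: a law of large numbers.} Put $J=p+5+2\lceil\log_2(1/\beta)\rceil$ and $W_k=H_k\cup\dots\cup H_{k+J}$. By the choice of $J$,
\begin{equation}\label{e:offW}
D_\mu(y,t)\le1+\beta\quad\text{for all }y\notin W_k\text{ and }\beta^22^{-k-3}\le t\le2^{-k-3}.
\end{equation}
Let $\Omega$ be the union of the finitely many unit cubes of the grid that meet $E$. For $\mu$-a.e.\ $x\in\Omega$, define
\[P_k(x)=\frac{\mu(W_k\cap Q_k(x))}{\mu(Q_k(x))},\qquad X_k=\one_{W_k}-P_k.\]
The function $X_k$ is bounded by $1$, is constant on cubes of side $2^{-k-J}$, and has $\mu$-mean zero on cubes of side $2^{-k}$. Hence $X_k$ and $X_{k'}$ are orthogonal in $L^2(\mu|_\Omega)$ when $|k-k'|\ge J$, and
\[\int_\Omega\Big|\frac1N\sum_{k=1}^NX_k\Big|^2\,d\mu\le\frac{2J\mu(\Omega)}N.\]
These bounds are summable along the perfect squares $N$. So the averages tend to $0$ almost everywhere along the squares, and then along all $N$ because $|X_k|\le1$. Together with \eqref{e:rare}, this shows that for $\mu$-a.e.\ $x\in E$,
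\begin{equation}\label{e:lln}
\liminf_{N\to\infty}\frac1N\sum_{k=1}^N\big(\one_{W_k}(x)+P_k(x)\big)\le\frac{2^{p+5}(J+1)\eps}\beta.
\end{equation}

\emph{Step 5: choosing the scale.} Fix a density point $x$ of $E$ at which \eqref{e:lln} and the conclusion of Step 2 hold. There are infinitely many central $k$ with
\[\one_{W_k}(x)+P_k(x)\le C_2\eps,\quad\text{where }C_2=2^{n+p+6}(J+1)/\beta.\]
Take $\eps<1/C_2$ and consider such a $k$. Then $x\notin W_k$, so $Q_k(x)$ is not high, and
\[\mu(Q_k(x))\le\mu(B(x,2^{p-k}))\le2\omega_s2^{(p-k)s}.\]
Put $r=\beta2^{-k-3}$, so that $B(x,r/\beta)\subseteq Q_k(x)$. If $\eps$ is small in terms of $n$, $s$, and $\beta$, then
\[\mu(B(x,r/\beta)\cap W_k)\le C_2\eps\,\mu(Q_k(x))\le\beta r^s.\]
Since $x$ is a density point of $E$, we also have $\mu(B(x,r/\beta)\setminus E)\le\beta r^s$ and $r/\beta\le r_0$ when $k$ is large. By \eqref{e:offW}, the set $Y=E\setminus W_k$ satisfies \eqref{e:crit}.
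\end{proof}

\section{Decomposition of measures with positive and finite lower density}\label{s:decomp}

We now assemble the results above. The following theorem is the counterpart for measures of the decompositions in \cite[\S6]{BL15}.

\begin{theorem}[decomposition]\label{t:main}
For $0<s\le n$ there is $\eps_*=\eps_*(n,s)>0$ with the following property. For every Radon measure $\mu$ on $\RR^n$, the set $\{x:0<\Theta_*(\mu,x)<\infty\}$ is a disjoint union $R\cup N$ of Borel sets such that:
\begin{enumerate}[(i)]
\item The measure $\mu|_R$ is $s$-rectifiable. For $\mu$-a.e.\ $x\in R$, we have $\Theta_*(\mu,x)=\Theta^*(\mu,x)$, and $\Tan(\mu,x)$ consists of a single multiple of a flat measure.
\item For $\mu$-a.e.\ $x\in N$, we have $A_*(\mu,x)>(1+\eps_*)\Theta_*(\mu,x)$.
\item For $\mu$-a.e.\ $x\in N$, the set $\Tan(\mu,x)$ contains no measure $c\nu$ with $\nu\in\cU$ and $0<c\le(1+\eps_*)\Theta_*(\mu,x)$.
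\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:main}
Let $\mu$ be a nonzero Radon measure on $\RR^n$ with $0<\Theta_*(\mu,x)<\infty$ for $\mu$-a.e.\ $x$. The following are equivalent:
\begin{enumerate}[(i)]
\item $s$ is an integer and $\mu$ is $s$-rectifiable;
\item $A_*(\mu,x)=\Theta_*(\mu,x)$ for $\mu$-a.e.\ $x$;
\item $A_*(\mu,x)\le(1+\eps_*)\Theta_*(\mu,x)$ for $\mu$-a.e.\ $x$;
\item for $\mu$-a.e.\ $x$, some member of $\Tan(\mu,x)$ equals $\Theta_*(\mu,x)\,\nu$ with $\nu\in\cU$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\eta_0$ be given by Lemma \ref{l:one}, and let $\eps$ be given by Lemma \ref{l:average} with $\eta=\eta_0$. Choose $\eps_*>0$ so that $(1+\eps_*)^2\le1+\min\{\eps,\eta_0\}$.

A countable union of Borel sets on which $\mu$ is $s$-rectifiable is again such a set. By exhaustion, we can therefore choose a Borel set $R\subseteq\{0<\Theta_*<\infty\}$ such that $\mu|_R$ is $s$-rectifiable and the remainder $N=\{0<\Theta_*<\infty\}\setminus R$ contains no such set of positive measure. Then (i) follows from (F3). By Lemma \ref{l:one}, we have the following statement.
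\begin{equation}\label{e:never}
\begin{gathered}
\text{For compact $E\subseteq N$ and $c>0$, the pair $(\mu/c,E)$}\\
\text{is not $\eta_0$-approximable by $\cU$ at any $(x,r)$.}
\end{gathered}
\end{equation}

The set $N$ is the union, over rational $a>0$ and integers $i\ge1$, of the Borel sets
\[N_{a,i}=\{x\in N:\Theta_*(\mu,x)\le(1+\eps_*)a\text{ and }D_\mu(x,r)\ge a\text{ for all }r\le1/i\}.\]
It suffices to prove (ii) and (iii) on one of these sets. Dividing $\mu$ by $a$, we may assume that $a=1$.

Suppose that (ii) fails. By inner regularity, there is a compact set $E\subseteq N_{1,i}$ with $\mu(E)>0$ on which $A_*\le(1+\eps_*)^2\le1+\eps$. Lemma \ref{l:average} then contradicts \eqref{e:never}.

For (iii), recall that almost all of $N_{1,i}$ is covered by countably many compact subsets $E$. By (F1), it is enough to consider a density point $x$ of such a set. Suppose that $\mu_{x,r_j}\to c\nu$, where $r_j\to0$, $\nu\in\cU$, and $0<c\le(1+\eps_*)^2$. We check Definition \ref{d:approx} for $(\mu/c,E)$ at $(x,r_j)$ with $j$ large. Condition (A1) holds because $1/c\ge1-\eta_0$, and (A3) holds by weak convergence. Condition (A2) holds because $\mu_{x,r_j}(B(0,1/\eta_0))$ is bounded and $x$ is a density point of $E$. This again contradicts \eqref{e:never}.
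\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
By (F3), statement (i) implies the other three. By Theorem \ref{t:main}, each of (ii), (iii), and (iv) forces $\mu(N)=0$, which gives (i).
\end{proof}

\section{Applications and future directions}\label{s:app}

We record two consequences and show that the theorem has no analogue for upper densities. We finish with some questions.

\subsection{The theorem of Preiss}
Since $A_*\le\Theta^*$, Corollary \ref{c:main} contains Preiss' theorem in its stable form: if $0<\Theta^*\le(1+\eps_*)\Theta_*<\infty$ almost everywhere, then $\mu$ is $s$-rectifiable. No part of that theorem was used above. Apart from standard measure theory, the proof relies only on Theorem \ref{t:marstrand}.

\subsection{Critical Riesz energy and packing measure}
For a finite measure $\mu$ and $0<\rho<1$, let
\[I_\rho(\mu)=\iint\max\{|x-y|,\rho\}^{-s}\,d\mu(x)\,d\mu(y).\]
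Let $\cP^s$ denote packing measure, normalized as in \cite{Mat95}. The growth rate of $I_\rho$ is a single number that can certify rectifiability.

\begin{corollary}
Let $X\subseteq\RR^n$ be a Borel set with $0<\cP^s(X)<\infty$. Let $\mu=\cP^s|_X$, and let $N$ be as in Theorem \ref{t:main}. Then
\[\liminf_{\rho\downarrow0}\frac{I_\rho(\mu)}{\log(1/\rho)}\ge s2^s\big(\cP^s(X)+\eps_*\cP^s(X\cap N)\big).\]
In particular, if the left side equals $s2^s\cP^s(X)$, then $s$ is an integer and $\mu$ is $s$-rectifiable.
\end{corollary}

\begin{proof}
By \cite[Theorem 6.10]{Mat95}, we have $\Theta_*(\mu,x)=2^s/\omega_s$ for $\mu$-a.e.\ $x$. Moreover,
\[\int\max\{|x-y|,\rho\}^{-s}\,d\mu(y)=s\omega_s\int_\rho^\infty D_\mu(x,t)\,\frac{dt}t.\]
By Fatou's lemma, the lower limit is at least $s\omega_s\int A_*(\mu,x)\,d\mu(x)$. Now apply Theorem \ref{t:main}(ii) on $N$, and use $A_*\ge\Theta_*$ on $R$.
\end{proof}

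\subsection{Upper densities}\label{s:upper}
The condition $0<A^*=\Theta^*<\infty$ does not imply rectifiability, even when the average density exists. The following construction is of a classical kind that goes back to Besicovitch, and we claim no novelty for it.

\begin{example}[$s=1$, $n=2$]
Let $a_j=2^{-j^2}$. Let $b_j(t)\in\{0,1\}$ be the parity of $\lfloor t/a_j\rfloor$, and put $f=\sum_{j\ge1}a_jb_j$. Let $\mu$ be the image of Lebesgue measure under $t\mapsto(t,f(t))$. Then $D_\mu\le1$ everywhere. By the Borel--Cantelli lemma, almost every $t$ satisfies $\dist(t,a_j\ZZ)>a_j/j^2$ for all large $j$. Fix such a $t$, and let $x=(t,f(t))$.

If $ja_{j+1}\le r\le a_j/j^2$, then $f$ varies by at most $2a_{j+1}$ on $[t-r,t+r]$. Hence $D_\mu(x,r)\ge(1-4/j^2)^{1/2}$. The remaining radii in $[a_{j+1},a_j]$ have logarithmic length $3\log j$, out of a total of $(2j+1)\log2$. Therefore $A_*=A^*=\Theta^*=1$ at $x$.

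Now let $I\ni t$ be the interval between consecutive points of $a_j\ZZ$. For large $j$, the digits $b_1,\dots,b_{j-1}$ are constant on $I$ and its two neighbors, while $b_j$ changes. So $f$ differs from $f(t)$ by more than $3a_j/4$ on both neighbors, and $D_\mu(x,3a_j/4)\le2/3$. The density thus exists almost nowhere. By (F3), $\mu$ is not rectifiable on any set of positive measure.
\end{example}

\subsection{Directions for future research}
Our constant $\eps_*$ is not explicit, because compactness was used in Lemma \ref{l:one} and in the first step of Lemma \ref{l:average}.

\begin{problem}
Find an explicit lower bound for $\eps_*(n,s)$.
\end{problem}

Theorem \ref{t:main} shows that, on the unrectifiable part, the density ratio cannot be close to its lower limit at nearly all scales. It is natural to ask how frequently it can be.

\begin{problem}
Suppose that for $\mu$-a.e.\ $x$ we have $0<\Theta_*(\mu,x)<\infty$ and there is $c_x>0$ such that, for every $\eps>0$, the set $\{r:D_\mu(x,r)\le(1+\eps)\Theta_*(\mu,x)\}$ has upper logarithmic density at least $c_x$. Must $\mu$ be $s$-rectifiable?
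\end{problem}

Finally, the proof of Theorem \ref{t:detect} uses the fact that an orthogonal projection maps balls into balls of the same radius. Other geometries may require a different idea.

\begin{problem}
Does the density theorem for codimension one measures in parabolic space \cite{MMP22} remain true under the hypothesis \eqref{e:hyp}?
\end{problem}

\end{document}
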